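\documentclass[10pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\GY}{\mathcal{GY}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\CPb}{\overline{CP}{}^2}
\newcommand{\tH}{\widehat{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A One-Sided Conformally Invariant Classification Theorem in Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chen and Zhu classified the closed 4-manifolds on which both halves of the Weyl tensor are small compared with the Yamabe constant. We drop all assumptions on $W_-$ and keep their sharp constant. We prove that the fundamental group is still virtually free, and that a finite cover is $s$-cobordant, hence homotopy equivalent, to a connected sum of copies of $\CPb$ and $S^1\times S^3$. This applies to every closed manifold with half positive isotropic curvature, and in particular to anti-self-dual manifolds of positive scalar curvature. It answers a question of Chen and Zhu up to finite covers and $s$-cobordism.
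\end{abstract}

\section{Introduction}

A basic problem of conformal geometry is to read the topology of a manifold from conformal invariants. Throughout, $M$ is a closed connected smooth 4-manifold. The Yamabe constant of the conformal class $\cC_g$ of a metric $g$ is
$$
\Y(M,\cC_g)=\inf_{g'\in\cC_g}\frac{\int_M R_{g'}\,dv_{g'}}{(\int_M dv_{g'})^{1/2}}.
$$
Its positivity does not restrict the fundamental group, so further hypotheses are needed. An orientation splits the 2-forms as $\Lambda^2_+\oplus\Lambda^2_-$, and the curvature operator becomes
$$
Rm=\begin{pmatrix}A&B\\ {}^tB&C\end{pmatrix},\qquad A=\frac R{12}+W_+,\quad C=\frac R{12}+W_-.
$$
We write $\lambda_{\max}(W_\pm)\geq0$ for the largest eigenvalue of $W_\pm$. Chen and Zhu extended the conformal sphere theorem of Chang, Gursky and Yang \cite{CGY} as follows.

\begin{theorem}[Chen--Zhu \cite{CZ}]\label{tCZ}
Suppose that $\Y(M,\cC_g)>0$ and
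$$
\int_M[\max\{\lambda_{\max}(W_+),\lambda_{\max}(W_-)\}]^2dv_g<\frac1{36}\Y(M,\cC_g)^2.
$$
Then $M$ is diffeomorphic to a connected sum of copies of $S^4$, $RP^4$ and compact isometric quotients of $\mathbb R\times S^3$.
\end{theorem}

Later, Chang, Gursky and Zhang \cite{CGZ} and Lai \cite{Lai} obtained gap theorems beyond the threshold of \cite{CGY}. Their hypotheses force the fundamental group to be finite. Our aim is to remove $W_-$ from Theorem \ref{tCZ} without assuming anything about the fundamental group. Put
$$
M_{k,l}=S^4\,\#\,k\,\CPb\,\#\,l\,(S^1\times S^3),\qquad k,l\geq0.
$$

\begin{theorem}\label{tmain}
Let $(M,g)$ be a closed oriented Riemannian 4-manifold such that
\begin{equation}\label{pinch}
\begin{split}
&(i)\quad \Y(M,\cC_g)>0,\\
&(ii)\quad \int_M\lambda_{\max}(W_+)^2\,dv_g<\frac1{36}\Y(M,\cC_g)^2.
\end{split}
\end{equation}
Let $k=b_2(M)$ and $l=b_1(M)$. Then the following hold.
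\begin{itemize}
\item[(A)] The group $\pi_1(M)$ is virtually free. More precisely,
$$\pi_1(M)\cong(G_1\rtimes\Z)*\cdots*(G_l\rtimes\Z),$$
where each $G_i$ is finite, $H^4(G_i;\Z)\cong\Z/|G_i|$, and $\Z$ acts trivially on $H^4(G_i;\Z)$.
\item[(B)] The $\Z[\pi_1(M)]$-module $\pi_2(M)$ is free of rank $k$, and in some basis the equivariant intersection form has matrix $-I_k$.
\item[(C)] $M$ has a finite cover with torsion-free fundamental group. Every such cover $M'$ is topologically $s$-cobordant, hence homotopy equivalent, to $M_{k',l'}$, where $k'=b_2(M')$ and $l'=b_1(M')$. If $l\leq1$, then $M'$ is homeomorphic to $M_{k',l'}$.
\end{itemize}
\end{theorem}

\begin{remark}
For oriented manifolds the hypothesis of Theorem \ref{tCZ} implies (\ref{pinch}), and it forces $b_2=0$. In contrast, every $M_{k,l}$ has a metric satisfying (\ref{pinch}). The constant $\frac1{36}$ is optimal even for virtual freeness alone. Both facts are shown in Section \ref{sproof}. The price of the weaker hypothesis is that we do not determine the diffeomorphism type.
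\end{remark}

Condition (ii) is automatic when $W_+=0$, so we obtain the following.

\begin{corollary}\label{casd}
Statements (A), (B) and (C) hold for every closed anti-self-dual 4-manifold of positive scalar curvature.
\end{corollary}

In the case of equality the only exceptions come from K\"ahler geometry.

\begin{theorem}\label{trigid}
Let $(M,g)$ be a closed oriented Riemannian 4-manifold with $\Y(M,\cC_g)>0$ and
$$
\int_M\lambda_{\max}(W_+)^2\,dv_g=\frac1{36}\Y(M,\cC_g)^2.
$$
Then exactly one of the following occurs:\\
(a) statements (A), (B) and (C) hold;\\
(b) $\cC_g$ contains a Yamabe minimizer which is K\"ahler, compatibly with the orientation, on $M$ or on a double cover of $M$.
\end{theorem}

Both theorems come from a statement about a modified Yamabe invariant of the kind introduced in \cite{Gur,GL}. Following \cite{CZ}, set $\sigma^+_g=R_g-6\lambda_{\max}(W_+)$ and
$$
\GY_+(M,\cC)=\inf_{g\in\cC}\frac{\int_M\sigma_g^+\,dv_g}{(\int_Mdv_g)^{1/2}},\qquad
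\GY_+(M)=\sup_{\cC}\GY_+(M,\cC).
$$
Then $\GY_+(M)>0$ if and only if some metric has $\sigma^+>0$. This pointwise condition is the half positive isotropic curvature studied by Richard and Seshadri \cite{RS}.

\begin{theorem}\label{tGY}
Statements (A), (B) and (C) hold for every closed oriented 4-manifold with $\GY_+(M)>0$.
\end{theorem}

In the absence of 2-torsion this determines the possible groups exactly.

\begin{corollary}\label{codd}
A group without elements of order two is the fundamental group of a closed oriented 4-manifold with $\GY_+>0$ if and only if it is a free product of finitely many groups
$$
\langle x,t\mid x^n=1,\ txt^{-1}=x^a\rangle,\qquad n\geq1\text{ odd},\quad a^2\equiv1\pmod n.
$$
\end{corollary}

At the end of Section 3 of \cite{CZ}, Chen and Zhu asked whether every manifold with $\GY_+>0$ is a connected sum of copies of $\CPb$ and a manifold from Theorem \ref{tCZ}. Theorem \ref{tGY} gives an affirmative answer up to finite covers and $s$-cobordism. We do not settle the smooth question; see Remark \ref{ropen}.

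The earlier results known to us are the following. The Bochner formula gives $b_2^+=0$ \cite{MW,Gur,CZ,RS}. For simply connected manifolds the homeomorphism type then follows from the theorems of Donaldson and Freedman, as in LeBrun's work on self-dual metrics \cite{Le}. Reznikov \cite{Re} asked which fundamental groups occur in the setting of Corollary \ref{casd}. He proved that such a group maps onto $\Z$ if it has a nontrivial finite-dimensional unitary representation.

The proof of Theorem \ref{tCZ} rests on the Ricci flow with surgery \cite{CTZ}, which needs both halves of the curvature condition. Our proof of Theorem \ref{tGY} uses a linear equation on the universal cover $X$ instead. We cut off the differential of a step function near the midpoint of a geodesic, and correct it to an exact form by inverting the Laplacian on $\Lambda^2_+$. An $L^\infty$ estimate shows that the primitive changes by a definite amount along the geodesic. An $L^1$ estimate shows that it hardly changes along any path which stays far from the midpoint. So no such path joins the endpoints, and $X$ is quasi-isometric to a tree. We then diagonalize the intersection form of $X$ by lifting vectors from a large finite cover, and locate the finite subgroups by their action on the ends of $X$.

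\begin{remark}
Several ingredients have precedents. Scalar domination for forms on universal covers is used by Elworthy, Li and Rosenberg \cite{ELR}. Donaldson's theorem was applied to finite covers by Friedl, Hambleton, Melvin and Teichner \cite{FHMT} when $\pi_1=\Z$; for that group see also Kawauchi \cite{Ka}. Counting fixed ends by group cohomology is due to Crisp \cite{Cr}, and was extended to higher dimensions in \cite{BBH}. The exclusion of dihedral groups in the Appendix is analogous to a theorem of Edmonds \cite{Ed} on actions on spheres.
\end{remark}

\section{One-Sided Yamabe Invariant}

From now on $M$ is oriented. We write $\triangle=\tr\nabla^2$ and $\Delta_H=dd^*+d^*d$, and $d^+\phi$ denotes the self-dual part of $d\phi$. The first lemma is the usual passage from integral to pointwise conditions; compare \cite{GL,CZ}.

\begin{lemma}\label{lconf}
(1) $\GY_+(M,\cC_g)>0$ if and only if $\cC_g$ contains a metric with $\sigma^+>0$.

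(2) Suppose that $\Y=\Y(M,\cC_g)>0$ and $6\|\lambda_{\max}(W_+)\|_{L^2}\leq\Y$. Then either $\GY_+(M,\cC_g)>0$, or equality holds and $\cC_g$ contains a Yamabe minimizer with $\sigma^+\equiv0$.
\end{lemma}

\begin{proof}
Let $\mathcal L=-6\triangle+\sigma_g^+$. Then $\sigma^+_{u^2g}=u^{-3}\mathcal Lu$, and $\GY_+(M,\cC_g)$ is the infimum of $\int u\mathcal Lu/\|u\|_{L^4}^2$. If $\sigma_g^+>0$, this infimum is positive by the Sobolev inequality.

Let $\mu$ be the first eigenvalue of $\mathcal L$ and $u>0$ its eigenfunction. Since $\sigma_g^+$ is Lipschitz, $u\in C^{2,\alpha}$. If $\mu>0$, a smooth $C^2$-approximation of $u$ gives a metric with $\sigma^+>0$. As $\GY_+(M,\cC_g)>0$ implies $\mu>0$, this proves (1). In case (2), H\"older's inequality gives
\begin{align*}
\mu\int u^2&=\int(6|\nabla u|^2+Ru^2)-6\int\lambda_{\max}(W_+)u^2\\
&\geq\big(\Y-6\|\lambda_{\max}(W_+)\|_{L^2}\big)\|u\|_{L^4}^2\geq0.
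\end{align*}
If $\mu=0$, equality holds throughout. Then $u$ minimizes the Yamabe functional, so it is smooth, and $\sigma^+_{u^2g}=0$.
\end{proof}

Suppose now that $\sigma_g^+\geq3\kappa$ for a constant $\kappa>0$. On self-dual 2-forms we have
\begin{equation}\label{weitz}
\Delta_H=2d^+d^*=\nabla^*\nabla+\frac R3-2W_+,\qquad \frac R3-2W_+\geq\kappa.
\end{equation}
Hence every finite cover of $M$ has $b_2^+=0$. If $\tau$ denotes the signature, then $\chi+\tau=2-2b_1+2b_2^+$ is multiplicative under covers. So a cover $M'$ of degree $d$ satisfies
\begin{equation}\label{mult}
b_2(M')=d\,b_2(M),\qquad 1-b_1(M')=d\,(1-b_1(M)).
\end{equation}
In particular $\pi=\pi_1(M)$ is trivial or infinite.

For the rest of this section let $\pi$ be infinite, and let $X$ be the Riemannian universal cover. The positive constants $c,C,C_0$ depend only on $(M,g)$.

Every 1-Lipschitz function $\rho$ on $X$ has a smoothing $\bar\rho$ with
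\begin{equation}\label{smooth}
|\bar\rho-\rho|\leq1,\qquad |\nabla\bar\rho|+|\triangle\bar\rho|\leq C_0.
\end{equation}
Indeed, lift a finite partition of unity on $M$ to a partition $\{\psi_j\}$ on $X$ whose supports have diameter at most 1. Choose $z_j\in\supp\psi_j$ and put $\bar\rho=\sum\rho(z_j)\psi_j$. The bounds at a point $z$ follow from $\bar\rho-\rho(z)=\sum(\rho(z_j)-\rho(z))\psi_j$.

The next lemma is the analytic core of the paper.

\begin{lemma}\label{lprim}
For every compactly supported smooth 1-form $\phi$ on $X$ there is a smooth function $f$ on $X$ with the following properties.

(1) If $s\geq2$ and $d\phi=0$ on $B(z,s)$, then
$$|df-\phi|(z)\leq Ce^{-cs}\sup|d\phi|.$$

(2) If $s\geq4$ and $x,y$ are joined by a path at distance at least $s$ from $\supp\phi$, then, whatever the length of the path,
$$|f(y)-f(x)|\leq Ce^{-cs}\int_X|d\phi|.$$
\end{lemma}

\begin{proof}
If $d\phi=0$, take a primitive of $\phi$. Otherwise let $\rho$ be the distance from $\supp d\phi$, and let $\eta=2d^+\phi$. By (\ref{smooth}) we can fix $c>0$ so small that $w_\pm=e^{\pm c\bar\rho}$ satisfy
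\begin{equation}\label{super}
(-\triangle+\kappa)w_\pm\geq\frac\kappa2w_\pm.
\end{equation}

Step 1. We solve $\Delta_H\beta=\eta$ in $\Lambda^2_+$. Exhaust $X$ by smooth compact domains $D_j$ containing $\supp\phi$. By (\ref{weitz}), the problems
$$
\Delta_H\beta_j=\eta,\qquad(-\triangle+\kappa)v_j=|\eta|
$$
have unique solutions on $D_j$ which vanish on the boundary. Kato's inequality gives $(-\triangle+\kappa)|\beta_j|\leq|\eta|$ weakly, so $|\beta_j|\leq v_j$. Since $|\eta|\leq e^c\sup|\eta|\,w_-$, the maximum principle and (\ref{super}) give $v_j\leq C\sup|\eta|\,w_-$. The outward normal derivative of $v_j$ is nonpositive, so Green's formula gives
$$
\int_{D_j}|\eta|w_+\geq\int_{D_j}v_j(-\triangle+\kappa)w_+\geq\frac\kappa2\int_{D_j}v_jw_+.
$$
Also $\int(|\nabla\beta_j|^2+\kappa|\beta_j|^2)\leq\int\langle\eta,\beta_j\rangle$, so the $\beta_j$ are bounded in $W^{1,2}$. A subsequence converges smoothly on compact sets to a solution $\beta\in W^{1,2}(X)$ with
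\begin{equation}\label{decay}
|\beta|\leq Ce^{-c\rho}\sup|d\phi|,\qquad\int_Xe^{c\rho}|\beta|\leq C\int_X|d\phi|.
\end{equation}

Step 2. The form $\alpha=\phi-d^*\beta$ lies in $L^2$, and $d^+\alpha=0$ by (\ref{weitz}). For a compactly supported cutoff $\zeta$, Stokes' theorem gives
\begin{align*}
\int\zeta^2|d\alpha|^2&=-\int\zeta^2d\alpha\wedge d\alpha=2\int\zeta\,d\zeta\wedge\alpha\wedge d\alpha\\
&\leq2\sup|d\zeta|\,\|\alpha\|_{L^2}\|\zeta d\alpha\|_{L^2}.
\end{align*}
Since $X$ is complete, we may let $\zeta\to1$ with $\sup|d\zeta|\to0$. Thus $d\alpha=0$. As $X$ is simply connected, $\alpha=df$ for some $f$.

Step 3. If $\rho(z)\geq2$, then $\Delta_H\beta=0$ on $B(z,2)$. Interior elliptic estimates, which are uniform because $M$ is compact, give
\begin{equation}\label{interior}
\sup_{B(z,1)}|df-\phi|\leq C\sup_{B(z,1)}|\nabla\beta|\leq C\int_{B(z,2)}|\beta|.
\end{equation}
Together with the first bound in (\ref{decay}), this proves (1).

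For (2), fix a maximal 1-separated set $Z\subset X$. The open balls $B(z,1)$, $z\in Z$, cover $X$, and the balls $B(z,2)$ have overlap at most $C$. Among the unit balls meeting the path, take a shortest chain $B(z_1,1),\dots,B(z_N,1)$ from $x$ to $y$ in which consecutive balls intersect. The $z_i$ are then distinct. Moreover $\phi=0$ and $\rho\geq s-3$ on each $B(z_i,2)$. By (\ref{interior}),
$$
|f(y)-f(x)|\leq2\sum_i\sup_{B(z_i,1)}|df|\leq C\int_{\{\rho\geq s-3\}}|\beta|.
$$
The second bound in (\ref{decay}) finishes the proof.
\end{proof}

\section{Topology of the Universal Cover}

In this section $\sigma_g^+>0$, and $\pi$ and $X$ are as above. We use Manning's criterion \cite[Theorem 4.6]{Ma}. It says that a geodesic space is quasi-isometric to a tree if there is a $D$ such that any two points $x,y$ have a midpoint $m$ for which every path from $x$ to $y$ meets $B(m,D)$. A finitely generated group which is quasi-isometric to a tree is virtually free; see \cite{An}.

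\begin{lemma}\label{lfree}
The group $\pi$ is virtually free.
\end{lemma}

\begin{proof}
We may assume that $\pi$ is infinite. As $\pi$ is quasi-isometric to $X$, it suffices to check Manning's criterion on $X$. Let $\gamma:[-a,a]\to X$ be a minimizing unit speed geodesic from $x$ to $y$, and let $m=\gamma(0)$. We shall take $D>2$, so we may assume $a>2$.

Put $b=d(x,\cdot)-a$ and $\rho=d(m,\cdot)$. Then $b(\gamma(t))=t$ and $\rho(\gamma(t))=|t|$. Fix a smooth function $\xi$ with $0\leq\xi'\leq1$ which is $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. For $r\geq12$ define
$$
h=\xi(\bar b),\qquad\zeta=1-\xi(\bar\rho-r),\qquad\phi=\zeta\,dh.
$$
The form $\phi$ is supported in $\{\rho\leq r+2\}$. Along $\gamma$, the form $dh$ vanishes for $|t|>2$, while $\zeta=1$ for $|t|\leq2$. Hence
$$\int_\gamma\phi=h(y)-h(x)=1.$$
Next, $d\phi=d\zeta\wedge dh$ has norm at most $C_0^2$, and its support lies in $\{|b|\leq2\}\cap\{\rho\geq r-2\}$. The distance from $\gamma(t)$ to this set is at least
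$$
\max\{|t|-2,\ r-2-|t|\}\geq\frac{|t|+r}3-2\geq2.
$$
Let $f$ be given by Lemma \ref{lprim}. By part (1),
$$
|f(y)-f(x)-1|\leq C\int_{-\infty}^\infty e^{-c(|t|+r)/3}\,dt\leq Ce^{-cr/3}.
$$
Fix $r$, depending only on $(M,g)$, so that the right side is at most $\frac12$. Then $\int_X|d\phi|\leq C$, independently of $x$ and $y$. If some path from $x$ to $y$ avoids $B(m,r+2+s)$ with $s\geq4$, part (2) gives
$$\tfrac12\leq f(y)-f(x)\leq Ce^{-cs}.$$
This bounds $s$ in terms of $(M,g)$, which proves the criterion.
\end{proof}

\begin{remark}
In any dimension, the same proof shows that a closed manifold whose Weitzenb\"ock curvature term on 2-forms is positive definite has virtually free fundamental group. In Lemma \ref{lprim} one solves $\Delta_H\beta=d\phi$ in $\Lambda^2$. Then $d\alpha=d^*d\beta$, and Step 2 follows from $\int\zeta^2|d\alpha|^2=2\int\langle\zeta\,d\zeta\wedge d\alpha,d\beta\rangle$ and $d\beta\in L^2$. In even dimensions this hypothesis is implied by positive isotropic curvature \cite{MW}, for which a full classification by Ricci flow is now available \cite{CTZ,BT}.
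\end{remark}

We turn to $L=H_2(X;\Z)=\pi_2(M)$. Let $\langle u,v\rangle=-u\cdot v$ be the negative of the intersection number in $X$. A \emph{unit vector} is an element with $\langle e,e\rangle=1$. We need two known facts.

First, if a closed oriented 4-manifold has free fundamental group $F$, then its $\pi_2$ is a finitely generated free $\Z F$-module and its equivariant intersection form is nonsingular. Stable freeness and nonsingularity are in \cite[Sections 3 and 4]{HKT}, and freeness follows from \cite{Ba}. Second, a definite intersection form of a closed oriented smooth 4-manifold is diagonalizable over $\Z$, whatever the fundamental group \cite{Do}.

\begin{lemma}\label{llattice}
The lattice $L$ has an orthonormal $\Z$-basis which $\pi$ permutes freely, with $b_2(M)$ orbits.
\end{lemma}

\begin{proof}
Let $F\subset\pi$ be a free normal subgroup of finite index, and let $u_1,\dots,u_n$ be a $\Z F$-basis of $L$. The matrix $H$ with entries $H_{ij}=\sum_{h\in F}\langle u_i,hu_j\rangle h$ is invertible over $\Z F$. Let $N$ be the sum of the absolute values of all the integer coefficients in $H^{-1}$. Make the $\Z$-basis $I=\{hu_i\}$ into a graph by joining distinct elements whose product is nonzero. This graph is locally finite, and $F$ acts freely on its vertices with $n$ orbits.

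Step 1. Let $K\subset F$ be normal of finite index. Since $H_2(K)=H_3(K)=0$, the group $H_2(X/K;\Z)$ equals the group of coinvariants $L_K=\Z[K\backslash I]$. The negative of its intersection form is
$$\langle\bar u,\bar v\rangle=\sum_{h\in K}\langle u,hv\rangle.$$
This form is positive definite because $b_2^+(X/K)=0$. Its Gram matrix is the image of $H$ in the regular representation of $F/K$. The inverse matrix is the image of $H^{-1}$, so it has operator norm at most $N$. Hence $|v|^2\leq N\langle v,v\rangle$ on $L_K$, where $|v|$ is the Euclidean norm of the coordinate vector.

It follows that a unit vector of $L_K$ is supported on at most $N$ vertices of the quotient graph $K\backslash I$. Its support is connected. Otherwise it would be the sum of two nonzero orthogonal vectors, and its square would be at least 2.

Step 2. Free groups are residually finite. So for $0\neq v\in L$ we can choose $K$ such that $\bar v\neq0$ and $\langle\bar v,\bar v\rangle=\langle v,v\rangle$. Thus $L$ is positive definite.

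We can also choose $K$ so that its nontrivial elements move every vertex of $I$ a distance greater than $2N+1$. Let $U$ and $\bar U$ be the closed balls of radius $N$ about $u_i$ and $\bar u_i$. The projection $\Z[U]\to\Z[\bar U]$ is then a bijective isometry. By Donaldson's theorem, $\bar u_i=\sum_e\langle\bar u_i,e\rangle e$, where $e$ runs over an orthonormal basis of $L_K$. If $\langle\bar u_i,e\rangle\neq0$, the support of $e$ comes within distance 1 of $\bar u_i$, so it lies in $\bar U$ by Step 1. Lifting to $\Z[U]$, we see that $u_i$ is an integral combination of unit vectors of $L$.

So the set $E$ of unit vectors generates $L$. By the Cauchy--Schwarz inequality and integrality, two unit vectors are orthogonal unless they agree up to sign. Therefore any set of representatives of $E/\pm$ is an orthonormal basis.

Step 3. We show that $\pi$ acts freely on $E/\pm$. The subgroup $F$ does so, since it is torsion-free and each vector has finite support in $I$. Thus all stabilizers are finite, and it suffices to exclude $he=\pm e$ for $e\in E$ and $h$ of prime order $p$.

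If $p=2$, we use a parity argument of Bredon \cite{Bre}. Represent $e$ by a map $j:S^2\to X$ whose projection to $X/\langle h\rangle$ is a generic immersion. Interchanging $s$ and $t$ is a free involution of the finite set $\{(s,t):j(s)=hj(t)\}$. So $e\cdot he$ is even, a contradiction.

If $p$ is odd, consider the orthonormal basis of $L_F=H_2(X/F;\Z)$ coming from $E$. The element $h$ permutes it up to sign and fixes $\bar e$. Since $p$ is odd, each orbit contributes one invariant vector. The invariant subspace therefore has dimension greater than $b_2(X/F)/p$. But this dimension is the second Betti number of $(X/F)/\langle h\rangle$, which equals $b_2(X/F)/p$ by (\ref{mult}).

Finally, choose one unit vector for each orbit of $E/\pm$ and take all its translates. This is the required basis. The number of orbits is $b_2(X/F)/[\pi:F]=b_2(M)$.
\end{proof}

The freeness of $L$ restricts the finite subgroups of $\pi$. The proof of the next lemma is a computation in group cohomology and is given in the Appendix.

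\begin{lemma}\label{lends}
Every nontrivial finite subgroup $G\subset\pi$ fixes exactly two ends of $X$, and $H^4(G;\Z)\cong\Z/|G|$. An element of $\pi$ which normalizes $G$ and fixes both of these ends acts trivially on $H^4(G;\Z)$.
\end{lemma}

\section{Proof of Theorems}\label{sproof}

\begin{proof}[Proof of Theorem \ref{tGY}]
By Lemma \ref{lconf} we may assume $\sigma_g^+>0$. Statement (B) is Lemma \ref{llattice}.

For (A) we may assume that $\pi$ is infinite. By Lemma \ref{lfree} and \cite{KPS}, $\pi$ acts without inversions on a locally finite tree $T$, with finite stabilizers and finite quotient. The ends of $T$ and of $X$ are equivariantly identified.

For a nontrivial finite subgroup $G$, let $\ell(G)\subset T$ be the line joining the two ends in Lemma \ref{lends}. The group $G$ fixes this line pointwise, and $\ell(G')=\ell(G)$ whenever $1\neq G'\subset G$. For each such line $\ell$, let $T_\ell$ be the union of the fixed trees of all $G$ with $\ell(G)=\ell$. This is a subtree containing $\ell$. If a vertex $v$ lies in $T_\ell$, then $\ell=\ell(\pi_v)$, where $\pi_v$ is its stabilizer. So the trees $T_\ell$ are disjoint. They contain all vertices and edges with nontrivial stabilizer.

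Collapse each $T_\ell$ to a point. We get a $\pi$-tree with finite quotient and trivial edge stabilizers. Its nontrivial vertex stabilizers are the stabilizers $\pi_\ell$ of the lines. By Bass--Serre theory \cite{Se}, $\pi$ is the free product of a finitely generated free group and finitely many groups $\pi_\ell$.

An element reversing $\ell$ would fix a vertex $v\in\ell$. This is impossible, since $\pi_v$ fixes $\ell$ pointwise. So $\pi_\ell$ acts on $\ell$ by translations, with a finite kernel $G$. Some element of $\pi$ carries a vertex of $\ell$ to another vertex of $\ell$, and it lies in $\pi_\ell$ by disjointness. Hence $\pi_\ell=G\rtimes\Z$. The assertions about $H^4(G;\Z)$ are in Lemma \ref{lends}. The free group contributes factors with $G_i=1$. Each factor has first Betti number one, so there are $l$ factors. This proves (A).

For (C), a cover $M'$ with torsion-free fundamental group exists by (A), and it also has $\sigma^+>0$. Applying (A) and (B) to $M'$, we see that $F=\pi_1(M')$ is free of rank $l'$, and that $M'$ and $M_{k',l'}$ have isometric equivariant intersection forms.

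We now use \cite[Theorem C]{HKT} in the following form: two closed oriented 4-manifolds with free fundamental group, isometric equivariant intersection forms and equal Kirby--Siebenmann invariants are topologically $s$-cobordant. The hypotheses there on the Whitehead group and the assembly maps hold for free groups \cite{St,Ca}. The condition on $w_2$-types is automatic because $H^2(F;\Z/2)=0$. Both of our manifolds are smooth, so the theorem applies. If $l\leq1$, then $l'\leq1$ by (\ref{mult}), and the $s$-cobordism is a topological product by \cite{FQ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
Lemma \ref{lconf}(2) gives $\GY_+(M)>0$, so Theorem \ref{tGY} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trigid}]
In case (a) all finite covers have $b_2^+=0$, so the two cases exclude each other. Suppose that (a) fails. By Theorem \ref{tGY}, no metric on $M$ has $\sigma^+>0$. Lemma \ref{lconf} then gives a Yamabe minimizer $g_0\in\cC_g$ with $\sigma^+\equiv0$ and $R>0$.

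As in \cite{MW,CZ,RS}, we run the Ricci flow from $g_0$ on a short interval $[0,t_0)$. The scalar curvature stays positive. In evolving orthonormal frames, $\partial_tA=\triangle A+2(A^2+2A^\#+B\,{}^tB)$, where $A^\#$ is the cofactor matrix \cite{Ha}. The endomorphism $P=(\tr A)I-A$ has least eigenvalue $\sigma^+/6$, and it satisfies
\begin{equation}\label{flow}
\partial_tP=\triangle P+4AP+2Q,\qquad Q=(\tr S)I-S,\quad S=A^2+B\,{}^tB.
\end{equation}
Here $Q\geq0$. By the maximum principle, $P\geq0$. If $P$ were positive definite at one point, the strong maximum principle would give $\sigma^+>0$ everywhere at later times. So $P$ has a kernel at every point of $M\times[0,t_0)$.

Let $v$ be a unit null vector at a positive time. Since $P\geq0$, we have $(\partial_tP)(v,v)=0$ and $(\triangle P)(v,v)\geq0$. Then (\ref{flow}) forces
$$(\triangle P)(v,v)=Q(v,v)=0.$$
The second equality shows that $A$ vanishes on $v^\perp$. So $P$ has eigenvalues $0,\frac R4,\frac R4$. By continuity this also holds at $t=0$, and $\ker P$ is a smooth line bundle.

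For a local unit section $v$ of $\ker P$, differentiating $Pv=0$ twice gives $(\triangle P)(v,v)=2\sum_iP(\nabla_iv,\nabla_iv)$. As $\nabla_iv\perp v$, we get $\nabla v=0$ for $t>0$, and hence for $t=0$. Thus $g_0$ has a nonzero parallel self-dual form on $M$ or on a double cover. This is (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{codd}]
Suppose that a group $G=G_i$ in (A) has odd order. Its cohomology has period dividing 4, and its Sylow subgroups $P$ are cyclic \cite[VI.9]{Br}. The $p$-period is $2|N_G(P)/C_G(P)|$ by \cite{Sw}. Since $|G|$ is odd, all these periods equal 2. So $\mathrm{Hom}(G,\mathbb Q/\Z)=H^2(G;\Z)\cong\Z/|G|$, and $G$ is cyclic, say of order $n$. The automorphism $x\mapsto x^a$ acts on $H^4(G;\Z)$ as multiplication by $a^2$, so $a^2\equiv1\pmod n$.

Conversely, let $\omega=e^{2\pi i/n}$, and let $x=\mathrm{diag}(\omega,\omega^a)$ act on $S^3\subset\mathbb C^2$. Interchanging the two coordinates preserves the orientation and conjugates $x$ to $x^a$. The mapping torus of the induced isometry of $S^3/\langle x\rangle$ has the required group, and it has $W=0$ and $R>0$. Positivity of $\GY_+$ is preserved by connected sums \cite{CZ,RS}.
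\end{proof}

We finish with three examples.

\medskip
i) \emph{Every $M_{k,l}$ has a metric satisfying (\ref{pinch}).} The standard metrics on the summands have $W_+=0$ and positive Yamabe constant. Apply Kobayashi's connected sum construction \cite{Ko}, as in the Appendix of \cite{CZ}. The metrics are first modified on balls of radius $\delta$, with bounded curvature, so that they are flat near the centres. They are then joined by long conformally flat necks. The result has $\int|W_+|^2=O(\delta^4)$, while its Yamabe constant has a positive lower bound independent of $\delta$.

\medskip
ii) \emph{The constant $\frac1{36}$ is optimal.} Let $\Sigma$ be a closed oriented surface of curvature $-1$, and give $S^2$ the curvature $1+\delta$, where $0<\delta\leq1$. The product $S^2\times\Sigma$ is K\"ahler, with $R=2\delta$ and $\lambda_{\max}(W_+)=R/6$. Use the normalized volume measure, and let $u_0$ be the mean of a function $u$. Expanding the fourth power and using the Sobolev--Poincar\'e inequality, we get
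$$
\|u\|_{L^4}^2\leq u_0^2+4\|u-u_0\|_{L^4}^2\leq\|u\|_{L^2}^2+C\|\nabla u\|_{L^2}^2,
$$
with $C$ independent of $\delta$. For small $\delta$ this gives $R\|u\|_{L^4}^2\leq\int(6|\nabla u|^2+Ru^2)$. So the product metric is a Yamabe minimizer, and equality holds in (\ref{pinch})(ii). But $\pi_1(\Sigma)$ is not virtually free.

\medskip
iii) \emph{The obstruction is not detected by Betti numbers of covers.} Do surgery on $M_{0,2}$ along a circle representing $txt^{-1}x^{-2}$, where $x,t$ generate the fundamental group. The surgery has codimension three, so the result $M$ admits positive scalar curvature. It has $\chi(M)=0$ and $\pi_1(M)=\Z[\frac12]\rtimes\Z$. Every finite cover has $b_1=1$, and therefore $b_2=0$. Still, $\GY_+(M)\leq0$ in both orientations by Theorem \ref{tGY}.

\begin{remark}\label{ropen}
Two things separate Theorem \ref{tGY} from a full answer to the question of Chen and Zhu. First, when $\pi_1(M)$ has torsion, we have not identified the homotopy type of $M$ itself. In particular we have not shown that the groups $G_i$ of even order act freely on $S^3$. Second, we have not replaced $s$-cobordism by diffeomorphism.

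Already for $l=0$ and $k\leq1$, the second step would prove Conjecture 1.2 of \cite{CGZ}, which is recorded as open in \cite{Lai}. That conjecture predicts that $M$ is diffeomorphic to $S^4$ or $CP^2$ when $\Y=\Y(M,\cC_g)>0$ and
$$\int_M(|W_+|^2+|W_-|^2)\,dv_g<\frac{16}3\pi^2\chi(M).$$
By the Gauss--Bonnet formula the left side is then less than $\Y^2/12$. Since $\lambda_{\max}(W_\pm)^2\leq\frac23|W_\pm|^2$, condition (\ref{pinch}) holds in one orientation. The signature formula then gives $5k+8l<8$.
\end{remark}

\section{Appendix}

We use Tate cohomology $\tH^*$; see \cite[Chapter VI]{Br}. It vanishes on induced modules, in particular on free modules. For a finite group $G$ we have $\tH^0(G;\Z)=\Z/|G|$ and $\tH^{\pm1}(G;\Z)=0$.

\begin{proof}[Proof of Lemma \ref{lends}]
Since $\pi\neq1$, the manifold $X$ is noncompact. Its space of ends $\cE$ is compact, metrizable and totally disconnected. For a nonempty closed set $S\subset\cE$, let $J_S=C(S,\Z)/\Z$ be the group of continuous integer-valued functions modulo constants. Poincar\'e duality and $H^1(X)=0$ give isomorphisms of $\pi$-modules $H_3(X)\cong H^1_c(X)\cong J_\cE$.

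Lift a triangulation of $M$, and let $C_i$, $Z_i$, $B_i$ be the chains, cycles and boundaries of $X$. We have exact sequences
\begin{gather*}
0\to Z_2\to C_2\to C_1\to C_0\to\Z\to0,\qquad0\to B_2\to Z_2\to L\to0,\\
0\to Z_3\to C_3\to B_2\to0,\qquad0\to C_4\to Z_3\to J_\cE\to0.
\end{gather*}
The modules $C_i$ are free over $\Z G$, and so is $L$ by Lemma \ref{llattice}. Hence $\tH^i(G;\Z)\cong\tH^{i+4}(G;J_\cE)$ for all $i$.

Let $S\subset\cE$ be the closed set of ends with nontrivial stabilizer in $G$. The restriction $C(\cE,\Z)\to C(S,\Z)$ is onto. Its kernel consists of the compactly supported functions on $\cE\setminus S$. This set is a disjoint union of compact open sets which $G$ permutes freely, so the kernel is an induced module. If $S\neq\emptyset$, we conclude that
\begin{equation}\label{shift}
\tH^i(G;\Z)\cong\tH^{i+4}(G;J_S)\qquad\text{for all }i.
\end{equation}

Step 1. Let $G$ have prime order $p$. If $S$ were empty, then $C(\cE,\Z)$ would be induced, and we would get
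$$\Z/p\cong\tH^4(G;J_\cE)\cong H^5(G;\Z)=0.$$
So $S\neq\emptyset$. The group $G$ acts trivially on $S$, and (\ref{shift}) gives $\Z/p\cong J_S/pJ_S$. Therefore $S$ has exactly two points. It follows that $S$ is finite and nonempty for every nontrivial finite $G$.

Step 2. Let $G$ be cyclic. Of two distinct subgroups of prime order, one has odd order. It preserves the pair of ends fixed by the other, so it fixes both of them. Hence $S$ has two points. If a generator interchanged them, it would act on $J_S\cong\Z$ by $-1$. Then $\tH^4(G;J_S)=0$, contrary to (\ref{shift}). So every nontrivial element of finite order fixes exactly two ends.

Step 3. We claim that distinct involutions $z,z'$ in a finite subgroup of $\pi$ fix the same two ends. The involution $z$ normalizes $\langle zz'\rangle$, so it preserves the pair fixed by $zz'$. If $z$ fixes both points of this pair, so does $z'$, and the claim holds.

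Suppose instead that $z$ interchanges them. Let $h$ be a power of $zz'$ of prime order $p$, and apply (\ref{shift}) to the dihedral group $D=\langle h,z\rangle$ of order $2p$. The pair fixed by $h$ is one orbit in $S$, with stabilizer $\langle h\rangle$. The $p$ involutions outside $\langle h\rangle$ fix $2p$ further ends. These form two orbits with stabilizers of order 2. By Shapiro's lemma we obtain an exact sequence
$$
\tH^{i-1}(D;J_S)\to H^i(D;\Z)\to\Z/p\oplus(\Z/2)^2\to\tH^i(D;J_S)\to H^{i+1}(D;\Z)
$$
for every even $i>0$. By (\ref{shift}), the first term vanishes for $i=4$ and $i=6$.

If $p=2$, take $i=6$. Then $H^6(D;\Z)=(\Z/2)^4$ injects into $(\Z/2)^3$, which is absurd. If $p$ is odd, take $i=4$. Since $H^4(D;\Z)=\Z/2p$ and $H^5(D;\Z)=0$, we get an exact sequence
$$0\to\Z/2p\to\Z/p\oplus(\Z/2)^2\to\Z/2p\to0.$$
Comparing orders gives a contradiction. This proves the claim.

Step 4. Let $G$ be any nontrivial finite subgroup, and let $n_1\leq\dots\leq n_r$ be the orders of the stabilizers of its orbits in $S$. Count the pairs consisting of a nontrivial element and an end which it fixes. As for finite rotation groups, Step 2 gives
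$$
\sum_{j=1}^r\Big(1-\frac1{n_j}\Big)=2-\frac2{|G|}.
$$
So either $r=2$ and $n_1=n_2=|G|$, or $r=3$ and $n_1=2$. In the second case each of the $|G|/2$ points of the first orbit is fixed by an involution, so $|G|\leq4$ by Step 3. Then $S$ has only two points, by Steps 2 and 3, contradicting $r=3$.

Thus $S$ consists of two ends fixed by $G$, and $J_S$ is the trivial module $\Z$. Now (\ref{shift}) gives $H^4(G;\Z)\cong\tH^0(G;\Z)=\Z/|G|$. If $t$ normalizes $G$ and fixes both ends, then all the sequences used to derive (\ref{shift}) are sequences of $\langle G,t\rangle$-modules. So this isomorphism commutes with the action of $t$, which is trivial on $\tH^0(G;\Z)$.
\end{proof}

\end{document}
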